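\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}\newcommand{\cV}{\mathcal V}\newcommand{\cS}{\mathcal S}\newcommand{\cE}{\mathcal E}
\newcommand{\dv}{\operatorname{div}}\newcommand{\tr}{\operatorname{tr}}\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent STEP #1: (\textbf{#2.})}

\title{Weak solutions of the two-dimensional Euler equation\\ as limits of exact point vortex dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

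\begin{document}
\maketitle

\begin{abstract}
We characterize the mean-field limits of the point vortex system on the torus, with circulations of both signs. By the argument of Delort and Schochet, a limit along which circulation does not concentrate is a weak solution of the Euler equation. We prove the converse: every weak solution whose vorticity is a non-concentrating measure is such a limit. This covers all solutions with vorticity in $L^\infty_tL^p_x$, $p>1$, and all finite-energy vortex sheet solutions of one sign. The same solutions are limits of smooth unforced Euler flows. We also identify all the limits when concentration is allowed. The proof approximates the solution by controlled vortices, and then replaces the control by one freely moving dipole.
\end{abstract}

\noindent{\bf Keywords}: point vortices, mean-field limit, weak solutions of the Euler equation, selection problem, dipole scattering

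\section{Introduction}

Point vortices are a classical particle model of planar fluids. They serve as a numerical scheme, as a basis for statistical theories of turbulence, and as a test case for mean-field limits with singular interactions. On $\T^2=\R^2/\Z^2$, vortices with circulations $\Gamma_a\neq0$ move according to
\begin{equation}\label{PV}
\dot z_a=\sum_{b\ne a}\Gamma_bK(z_a-z_b),
\end{equation}
where $K$ is the periodic Biot--Savart kernel. When the vortices become many and weak, the measure $\sum_a\Gamma_a\delta_{z_a(t)}$ is expected to approach a solution of the Euler equation
\begin{equation}\label{Eu}
\partial_t\omega+\dv(u\,\omega)=0,\qquad u=K*\omega .
\end{equation}
For rough vorticity, \eqref{Eu} can have many solutions with the same initial datum \cite{BCK}. This leads to a selection problem: which solutions of \eqref{Eu} are limits of solutions of \eqref{PV}? Our answer, stated precisely in Section 3, is the following.

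\begin{theorem}\label{intro}
A path of measures is the limit of solutions of \eqref{PV} with circulations $\pm1/N$, bounded total absolute circulation and no concentration, if and only if it is a non-concentrating weak solution of \eqref{Eu}. The same holds with smooth solutions of \eqref{Eu} in place of point vortices.
\end{theorem}

Convergence of \eqref{PV} to a \emph{given} solution has been studied through stability estimates. Smooth solutions were treated in \cite{GHL,Sc96,Se}, and Rosenzweig \cite{Ro} reached bounded vorticity; see \cite{BDJ,NS} for recent methods in this direction. For rougher data the known results rely on compactness. Building on Delort's theorem \cite{De}, Schochet \cite{Sc95,Sc96} and Liu and Xin \cite{LX} showed that suitable point vortex approximations converge, along a subsequence, to \emph{some} weak solution. The ``only if'' part of Theorem \ref{intro} is their argument. We know of no earlier result which reaches an arbitrary prescribed solution outside the uniqueness classes.

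Other approximations do select. If the initial vorticity is in $L^p$, $p>1$, vanishing viscosity limits conserve the energy \cite{CLNS}, and limits of the vortex blob method in the plane are Lagrangian and conservative \cite{CCS}. By Theorem \ref{intro}, the exact vortex dynamics imposes no such restriction.

The proof has two parts. We first regularize the solution, sample its characteristics, and put the mismatch with the finite system into a control. This is the form of the recovery sequences built by Fornasier, Lisini, Orrieri and Savar\'e \cite{FLOS} for continuous interactions. Here the interaction is singular, and the control is not small in any norm on velocities. It is small as a \emph{stress}, and we show that it can be exerted by pushing along segments which join pairs of vortices. A similar reduction to pairwise forces appears in the theory of cable webs \cite{BMMS}.

We then remove the control. A tight pair of vortices with circulations $\pm\gamma$ travels fast along straight lines, and it can be made to bounce between the other vortices in any prescribed order. While it goes back and forth between two of them, it acts as if the product $\Gamma_j\Gamma_k$ had been increased by $\gamma^2$. The whole control is thus stored in the initial state of two additional vortices. Several ideas here have precedents. Dorsz and Glass \cite{DG} steer a vortex system with one vortex whose path is imposed from outside. Fast dipoles, created and stopped by auxiliary error terms, carry the Reynolds stress in the convex integration scheme of \cite{BCK}. Shuttling light bodies and prescribed sequences of close encounters are familiar in celestial mechanics \cite{MM,BM}.

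Our initial configurations depend on the whole solution to be approximated. They contain both signs and satisfy no uniform energy bound. We make no claim about random initial data, or about systems in which all the vortices have the same sign.

Section 2 collects the notation, and Section 3 contains the main statements and some examples. In Section 4 we show that a free dipole can reproduce the control. Section 5 estimates the stress generated by regularization. The main theorems are proved in Section 6.

\section{Notation and preliminary results}

We fix $T>0$ and identify $\R^2$ with $\C$, so that $x^\perp=\ii x$. Let $\Delta G=\delta_0-1$ on $\T^2$ and $K=\nabla^\perp G$. Near the origin, $G$ and $K$ differ by smooth functions from $\frac1{2\pi}\log|x|$ and from
\[
K_0(x)=\frac{x^\perp}{2\pi|x|^2}.
\]
The system \eqref{PV} conserves the Hamiltonian $\sum_{a<b}\Gamma_a\Gamma_bG(z_a-z_b)$.

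\subsection{Paths of measures}

For a signed measure $\mu$ on $\T^2$ we write $\|\mu\|$ for its total variation. We write $\|\mu\|_*$ for the supremum of $\int\varphi\,d\mu$ over the $1$-Lipschitz functions with $|\varphi|\le1$. A \emph{vorticity path} is a weakly$^*$ continuous family $\omega=(\omega_t)_{t\in[0,T]}$ of signed measures. We set $\dist(\omega,\omega')=\sup_t\|\omega_t-\omega'_t\|_*$ and
\[
M(\omega)=\sup_t\|\omega_t\|,\qquad k_\omega(r)=\sup_{t,x}|\omega_t|(B_r(x)),\qquad a(\omega)=\lim_{r\downarrow0}k_\omega(r),
\]
where balls are open. A path is \emph{non-concentrating} if $a(\omega)=0$. A sequence $\omega^N$ is \emph{bounded} if $\sup_NM(\omega^N)<\infty$, and \emph{non-concentrating} if $\lim_{r\downarrow0}\limsup_Nk_{\omega^N}(r)=0$.

\subsection{The symmetrized nonlinearity}

For $\varphi\in C^\infty(\T^2)$ put
\[
B_\varphi(\mu)=\frac12\iint_{x\ne y}K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\,d\mu\,d\mu,
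\qquad
[\varphi]=\sup|\nabla\varphi|+\sup|\nabla^{\rm sym}\nabla^\perp\varphi| .
\]
Fix a smooth radial function $0\le\chi\le1$, equal to $1$ near $0$ and supported in $B_1(0)$. For $0<r<1/4$ we split
\begin{equation}\label{split}
K(x)=\chi(x/r)K_0(x)+K^r(x),
\end{equation}
where $K^r$ is smooth and odd on $\T^2$. We have
\[
\big|K_0(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))\big|
=\frac{|(x-y)\cdot(\nabla^\perp\varphi(x)-\nabla^\perp\varphi(y))|}{2\pi|x-y|^2}\le\frac{[\varphi]}{2\pi}.
\]
Consequently, with an absolute constant $C$,
\begin{equation}\label{near}
\Big|B_\varphi(\mu)-\int\nabla\varphi\cdot(K^r*\mu)\,d\mu\Big|\le\|\mu\|\sup_x|\mu|(B_r(x))\,[\varphi],
\qquad |B_\varphi(\mu)|\le C\|\mu\|^2[\varphi].
\end{equation}

\subsection{One-sided Lipschitz fields}

\begin{lemma}\label{mono}
Let $A\subset\T^2\times\R^2$ be compact. Assume that $(w'-w)\cdot h\le|h|^2$ whenever $(x,w),(x+h,w')\in A$ and $|h|<1$. Then the fibre of $A$ over a.e.\ $x$ has at most one point. If a.e.\ fibre consists of a point $w(x)$, then
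\[
-\int\dv S\cdot w\,dx\le\int\tr S\,dx
\]
for every smooth field $S$ of symmetric positive semidefinite matrices.
\end{lemma}
\begin{proof}
The multivalued map $x\mapsto x-w$ is locally monotone, and a monotone map has at most one value outside a null set \cite{AA}. The mollifications $w_\eps$ satisfy the same one-sided inequality, so $\nabla^{\rm sym}w_\eps\le I$. Hence $-\int\dv S\cdot w_\eps=\int S:\nabla w_\eps\le\int\tr S$, and we let $\eps\to0$.
\end{proof}

\section{The approximation problem and main results}

\paragraph{The limit equation.}
A vorticity path has \emph{defect at most} $\Lambda\ge0$ if
\begin{equation}\label{defect}
\Big|\int\varphi\,d(\omega_t-\omega_s)-\int_s^tB_\varphi(\omega_\tau)\,d\tau\Big|\le\Lambda(t-s)[\varphi]
\qquad\text{for all }s<t,\ \varphi\in C^\infty(\T^2).
\end{equation}
It is a \emph{weak solution} if \eqref{defect} holds with $\Lambda=0$. This is the weak vorticity formulation of \cite{De,Sc95}. For vorticity of zero mean and velocity in $L^\infty_tL^2_x$, it is the usual distributional Euler equation for $u=K*\omega$.

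\paragraph{The approximating classes.}
We denote by $\cV_N$ the set of paths $\sum_a\Gamma_a\delta_{z_a(t)}$, where $(z_a)$ is a collision-free solution of \eqref{PV} on $[0,T]$ with finitely many vortices and $\Gamma_a=\pm1/N$. We denote by $\cS$ the set of smooth solutions of \eqref{Eu}. All the elements of $\cV_N$ and $\cS$ are weak solutions.

\paragraph{Main results.}
The basic statement bounds the additional circulation needed to approximate a given path.

\begin{theorem}[Approximation]\label{main}
Let $\omega$ be a vorticity path with defect at most $\Lambda$. Put $M=M(\omega)$ and $m=C_0\sqrt{\Lambda+Ma(\omega)}$, where $C_0$ is a suitable absolute constant. There are $\omega^N\in\cV_N$ with $\dist(\omega^N,\omega)\to0$ and
\[
\limsup_NM(\omega^N)\le M+m,\qquad
\limsup_Nk_{\omega^N}(r)\le k_\omega(2r)+4\pi Mr^2+m\quad\text{for every }r>0 .
\]
The same holds with $\omega^N\in\cS$.
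\end{theorem}

It yields two characterizations.

\begin{theorem}[Limits without concentration]\label{char}
For a vorticity path $\omega$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\omega$ is a non-concentrating weak solution;
\item[(b)] $\dist(\omega^N,\omega)\to0$ for a bounded non-concentrating sequence $\omega^N\in\cV_N$;
\item[(c)] $\dist(\omega^N,\omega)\to0$ for a bounded non-concentrating sequence $\omega^N\in\cS$.
\end{enumerate}
In (b) and (c) one can require $M(\omega^N)\to M(\omega)$. If $\|\omega_t\|$ is constant in time, then also $|\omega^N_t|\rightharpoonup^*|\omega_t|$ for every $t$.
\end{theorem}

\begin{theorem}[All limits]\label{all}
A vorticity path $\omega$ is the limit of a bounded sequence $\omega^N\in\cV_N$, or of a bounded sequence in $\cS$, if and only if there is a constant $C$ such that
\begin{equation}\label{lip}
\Big|\int\varphi\,d(\omega_t-\omega_s)\Big|\le C|t-s|\,[\varphi]\qquad\text{for all }s,t,\varphi .
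\end{equation}
\end{theorem}

In all cases the velocities converge in $C([0,T];L^q)$ for $q<2$, because convolution with $K$ is compact from measures to $L^q$.

\subsection{Examples}

\paragraph{Integrable vorticity.}
Paths which are bounded in $L^p$, $p>1$, or continuous in $L^1$, are non-concentrating. Theorem \ref{char} applies to every weak solution in these classes.

\paragraph{Vortex sheets.}
If $\omega_t\ge0$ is bounded in $H^{-1}$, then $k_\omega(r)\le C|\log r|^{-1/2}$ for small $r$. Every such weak solution is therefore a limit of point vortices. Since $\|\omega_t\|$ is constant, the proportion of negative vortices tends to zero.

\paragraph{Failure of selection.}
Bru\`e, Colombo and Kumar \cite{BCK} prove that, for some $p>1$, weak solutions on $\T^2$ with velocity in $L^\infty_tL^2_x$ and vorticity in $L^\infty_tL^p_x$ are not determined by their initial datum and need not conserve the energy. Hence two bounded non-concentrating sequences of point vortex solutions can have the same $L^p$ limit at time zero and different limits later. Such a limit can also fail to conserve the energy.

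\paragraph{Concentration.}
Every smooth function $\omega(t,x)$ with constant spatial mean satisfies \eqref{lip}. So the Euler equation is entirely lost if one drops the non-concentration condition.

\section{The finite dimensional problem}

In this section we fix $\gamma>0$ and circulations $\Gamma_1,\dots,\Gamma_n$ with $0<|\Gamma_k|\le\gamma/2$. A \emph{configuration} is a point $x\in(\R^2)^n$ whose components are distinct modulo $\Z^2$. Its \emph{sites} are the points $x_k+p$, $p\in\Z^2$. We put
\[
u_k(x)=\sum_{j\ne k}\Gamma_jK(x_k-x_j).
\]

\subsection{The controlled system}

A \emph{chord} $c=(j,k,p)$ is the oriented segment from $x_j$ to a different site $x_k+p$; the case $j=k$ is allowed. We write
\[
h_c=x_k+p-x_j,\qquad l_c=|h_c|,\qquad e_c=h_c/l_c .
\]
The \emph{clearance} of $c$ is the minimum of $l_c$ and of the distance from the segment to the sites other than its endpoints. The chord is \emph{free} if its clearance is positive. To each chord we associate the vector field $V^c$ given by
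\begin{equation}\label{Vc}
\Gamma_mV^c_m(x)=\gamma^2(\delta_{mk}-\delta_{mj})K_0(h_c),\qquad m=1,\dots,n .
\end{equation}
A \emph{controlled trajectory} is a $C^1$ curve of configurations such that
\begin{equation}\label{incl}
\dot x(t)\in u(x(t))+\operatorname{conv}\{V^c(x(t)):l_c\le3\}\qquad\text{for all }t\in[0,T].
\end{equation}
The purpose of this section is the following result.\begin{proposition}\label{real}
For every controlled trajectory $x$ and every $\eps>0$ there is a collision-free solution $(\hat x_1,\dots,\hat x_n,z_+,z_-)$ of \eqref{PV} on $[0,T]$, with circulations $(\Gamma_1,\dots,\Gamma_n,\gamma,-\gamma)$, such that $|\hat x_k-x_k|<\eps$ and $|z_+-z_-|<\eps$ on $[0,T]$.
\end{proposition}

We first reduce to controls which use one free chord at a time.

\begin{lemma}\label{switch}
Every controlled trajectory is a uniform limit of continuous curves of configurations $y$ of the following kind. There are times $0=t_0<\dots<t_\nu=T$ and chords $c_1,\dots,c_\nu$ such that, on $[t_{m-1},t_m]$, the chord $c_m$ is free for $y(t)$ and $\dot y=u(y)+V^{c_m}(y)$.
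\end{lemma}
\begin{proof}
The sites lying on a chord $c$ divide it into free chords $c'$. The contributions of the interior sites cancel, so that
\[
V^c=\sum_{c'}\frac{l_{c'}}{l_c}V^{c'},
\]
which is a convex combination. Let $\cK$ be a compact neighbourhood of $x([0,T])$ in the set of configurations, and let $\eps'>0$. By continuity and compactness there is $c_0>0$ with the following property. At each point of $\cK$, every $V^c$ with $l_c\le4$ is within $\eps'$ of a convex combination of fields of chords with length at most $5$ and clearance at least $2c_0$.

Take a small time step $\theta$ dividing $T$, and $y(0)=x(0)$. At a multiple $t$ of $\theta$ write $\dot x(t)=u(x(t))+\sum_c\lambda_cV^c(x(t))$ as in \eqref{incl}. Replace $\sum_c\lambda_cV^c(y(t))$ by an $\eps'$-close combination $\sum_c\lambda'_cV^c(y(t))$ of the above type. On $[t,t+\theta]$ solve $\dot y=u(y)+V^c(y)$ for a time $\lambda'_c\theta$, one chord after the other. For small $\theta$ the clearances stay above $c_0$, and
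\[
|y-x|(t+\theta)\le(1+C\theta)\,|y-x|(t)+\eps'\theta+o(\theta),
\]
with $C$ independent of $\eps'$. Gronwall's lemma gives $|y-x|\le C'\eps'+o(1)$. In particular $y$ stays in $\cK$.
\end{proof}

\subsection{Scattering of a dipole}

We describe the two additional vortices by $z=(z_++z_-)/2$ and $\xi=z_+-z_-$. Given a vortex at $X$ with circulation $\kappa\gamma$, $0<|\kappa|\le1/2$, we put
\[
w=\frac{X-z}{\xi},\qquad q=\frac1{w^2-1/4},\qquad ds=\frac{\gamma\,dt}{2\pi|\xi|^2}.
\]
A prime denotes the derivative in $s$. Suppose for the moment that these three vortices are alone in the plane. Since $K_0(x)=\ii/(2\pi\bar x)$ and $X-z_\pm=\xi(w\mp1/2)$, their equations are
\begin{equation}\label{three}
\xi'=-\ii\kappa\xi\bar q,\qquad z'=-\ii\xi(1+\kappa\bar w\bar q),\qquad X'=\ii\xi\bar q .
\end{equation}
Therefore
\begin{equation}\label{red}
w'=\Phi_\kappa(w):=\ii\big(1+(1+2\kappa\Re w)\bar q\big).
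\end{equation}
Far from $X$ the dipole moves in the direction $-\ii\xi$, and
\begin{equation}\label{far}
|\Phi_\kappa(w)-\ii|\le2/|w|\qquad\text{for }|w|\ge2 .
\end{equation}
The three-vortex problem is integrable, see \cite{Ar}. We only need to know that every deflection occurs.

\begin{lemma}\label{scat}
Let $R\ge10$. There are $0<\beta_1<\beta_2$ such that, for $\beta\in[\beta_1,\beta_2]$, the solution of \eqref{red} starting from $\beta-\ii R$ reaches the line $\Im w=R$ in finite time. The corresponding increment $\Theta(\beta)$ of $\arg\xi$ is continuous, and $|\Theta(\beta_1)-\Theta(\beta_2)|\ge4\pi$.
\end{lemma}
\begin{proof}
Let
\[
P(w)=\Big|\frac{w-1/2}{w+1/2}\Big|^{2\kappa},\qquad H(w)=(1+2\kappa\Re w)P(w).
\]
Since $\nabla\log P=2\kappa\bar q$, we have $\Phi_\kappa=\ii\nabla H/(2\kappa P)$. Thus $H$ is a first integral, and its critical points are the equilibria.

At an equilibrium $q$ is real, so $w$ is real or imaginary. A real equilibrium would solve $w^2+2\kappa w+3/4=0$, which has no real root. Hence the only equilibria are $\pm\ii\sqrt3/2$. At both of them $H=1$ and $q=-1$.

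At $w=\pm1/2$ the function $H$ tends to $0$ or to $+\infty$, and $P\to1$ at infinity. So
\[
Q=\{1/2\le H\le2,\ |\Im w|\le R\}
\]
is a compact subset of $\C\setminus\{\pm1/2\}$. By \eqref{far}, the lines $\Im w=\pm R$ are crossed only upwards, and transversally. In particular the orbit of $\beta-\ii R$ is not periodic.

Each point which is not an equilibrium has a flow box in which distinct orbit segments have distinct values of $H$. A non-periodic orbit crosses such a box at most once. It follows that the time spent by such an orbit in a compact set without equilibria is bounded by a constant depending only on that set.

For small $\beta>0$, the value $H(\beta-\ii R)$ is close to $1$ and different from $1$. The corresponding level set meets $Q$ in a compact set without equilibria. The orbit therefore leaves $Q$, necessarily through $\Im w=R$. By transversality, the exit time and $\Theta(\beta)=-\kappa\int\Re q\,ds$ are continuous in $\beta$.

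The orbit with $\beta=0$ stays on the imaginary axis and converges to $-\ii\sqrt3/2$. Hence the exit time tends to infinity as $\beta\downarrow0$. Let $U$ be a neighbourhood of the equilibria on which $\Re q\le-1/2$. The time spent in $Q\setminus U$ is bounded uniformly in $\beta$, and $q$ is bounded on $Q$. So $|\Theta(\beta)|\to\infty$ as $\beta\downarrow0$.
\end{proof}

\subsection{One flight}

We return to the $n+2$ vortices on the torus, whose \emph{state} is $(x,z,\xi)$. Fix a compact set $\cK$ of configurations and constants $c_0,L>0$. We use a small parameter $\alpha>0$ and put $R=\alpha^{-2}$. The constants in $O(\cdot)$ depend only on $\cK,c_0,L$ and the circulations. Those in $O_\alpha(\cdot)$ may also depend on $\alpha$.

Choose $b=b(\alpha)$ such that all the exit points in Lemma \ref{scat}, for $\kappa=\Gamma_k/\gamma$ and $k=1,\dots,n$, have $|\Re w|\le b-1$. A state \emph{leaves} the site $X$ if $w=(X-z)/\xi$ satisfies $\Im w=R$ and $|\Re w|\le b$.

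A \emph{fan along the chord $c$} is a continuous family of states, parametrized by a compact interval, which leave the initial site of $c$ and satisfy
\[
-\ii\xi=|\xi|\,e^{\ii\phi}e_c,\qquad|\phi|\le\alpha,
\]
with $\phi=\alpha$ at one endpoint of the interval and $\phi=-\alpha$ at the other.

Let $E(x)=\sum_{j<k}\Gamma_j\Gamma_kG(x_j-x_k)$. If a state with small $\xi$ leaves a site, the terms of the Hamiltonian which couple $z_\pm$ to $x$ add up to $O(1/R)$. So any two such states $(x,z,\xi)$ and $(x^0,z^0,\xi^0)$ on the same orbit satisfy
\begin{equation}\label{size}
|\xi|=|\xi^0|\exp\Big(\frac{2\pi}{\gamma^2}\big(E(x)-E(x^0)\big)\Big)\big(1+O(\alpha^2)\big).
\end{equation}

\begin{lemma}\label{flight}
For every small $\alpha$ there is $d_*>0$ with the following property. Let $c=(j,k,p)$ be a chord, and let $c'$ be a chord starting from the vortex $k$. Consider a fan along $c$ with $|\xi|\le d_*$. Assume that its configurations lie in $\cK$ and differ from each other by at most $c_0/100$. Assume also that in all of them $c$ and $c'$ have clearance at least $c_0$ and length at most $L$.

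Then there are a subinterval of parameters and a continuous time $t_*>0$ on it such that the solutions are collision-free on $[0,t_*]$ and their states at time $t_*$ form a fan along $c'$. With $d=|\xi(0)|$, they satisfy
\begin{align}
t_*&=\frac{2\pi d}{\gamma}\,l_c+O(\alpha d),\label{dt}\\
\Gamma_m\big(x_m(t_*)-x_m(0)\big)&=\Gamma_mu_m\,t_*+\delta_{mk}\,\gamma d\,(e_c-e_{c'})^\perp+O(\alpha d),\label{dx}
\end{align}
where the right-hand sides are evaluated at $x(0)$. Moreover $|x(t)-x(0)|+|\xi(t)|=O_\alpha(d)$ on $[0,t_*]$.
\end{lemma}
\begin{proof}
Let $X$ be a site of the vortex $m$, and let $\kappa=\Gamma_m/\gamma$. Suppose that $\xi$ is small, that $|z-X|\le L+1$, and that $z$ is at distance at least $c_0/4$ from all the other sites. Apart from the planar interaction of $X,z_+,z_-$, the equations then contain only smooth terms. These contribute $O(1)$ to $\dot z$, $O(|\xi|)$ to $\dot\xi$, and $u_m+O(|\xi|)$ to $\dot X$. Since $|w|=O(1/|\xi|)$, we obtain from \eqref{three}
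\begin{gather}
w'=\Phi_\kappa(w)+O(|\xi|),\qquad \frac{\xi'}{\xi}=-\ii\kappa\bar q+O(|\xi|^2),\qquad z'=-\ii\xi\big(1+\kappa\bar w\bar q+O(|\xi|)\big),\label{loc}\\
\frac d{dt}(\Gamma_mx_m+\gamma\xi)=\Gamma_mu_m+O(|\xi|),\qquad \dot x_{m'}=u_{m'}+O(|\xi|)\quad(m'\ne m).\label{imp}
\end{gather}
We write $l=l_c$ and $e=e_c$, evaluated at $x(0)$. Throughout, $d$ is small in terms of $\alpha$.

\step{1}{First half of the flight}
Let $X$ be the initial site of $c$, and let $0\le s\le s_1:=l/(2d)$. We argue up to the first time when the conditions for \eqref{loc}, or the bound $|\xi/\xi(0)-1|\le\alpha$, fail.

By \eqref{far} we have $w'=\ii+O(\alpha^2)$. Thus $\Im w\ge R+s/2$ and $\int|q|\,ds=O(\alpha^2)$. Now \eqref{loc} and \eqref{imp} give
\begin{equation}\label{straight}
\xi=\xi(0)\big(1+O(\alpha^2)\big),\qquad z=x_j(0)+sd\,e^{\ii\phi}e+O(\alpha^2),\qquad x=x(0)+O(d).
\end{equation}
So $z$ stays within $O(\alpha)$ of the first half of the chord. For small $\alpha$, none of the conditions fails before $s_1$.

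\step{2}{Second half of the flight}
From now on $X$ is the final site of $c$. By \eqref{straight}, the new variable $w$ satisfies
\[
w(s_1)=\frac{le^{-\ii\phi}-l/2+O(\alpha^2)}{\ii d}=\frac{-l\phi-\ii l/2+O(\alpha^2)}{d}.
\]
While $\Im w\le-R$ we have again $w'=\ii+O(\alpha^2)$ and $\int|q|\,ds=O(\alpha^2)$. The same continuity argument extends \eqref{straight}, with $z$ within $O(\alpha)$ of the second half of the chord. Hence $w$ reaches the line $\Im w=-R$, transversally, at
\[
s_2=\frac{l+O(\alpha^2)}{d},\qquad\text{with}\qquad\beta:=\Re w(s_2)=\frac{-l\phi+O(\alpha^2)}{d}.
\]
The number $\beta$ depends continuously on the parameter of the fan. At the two endpoints it is large and has opposite signs. We restrict to a subinterval on which $\beta\in[\beta_1,\beta_2]$, with the values $\beta_1$ and $\beta_2$ at the endpoints.

\step{3}{Scattering}
For $\beta\in[\beta_1,\beta_2]$, the orbits of Lemma \ref{scat} have bounded exit times and stay in a compact subset of $\C\setminus\{\pm1/2\}$. The equations \eqref{loc} are $O_\alpha(d)$ perturbations of \eqref{three} and \eqref{red}. By continuous dependence and transversality, $w$ reaches $\Im w=R$ at a time $t_*$ which is continuous in the parameter, and the state then leaves $X$. This stage lasts $O_\alpha(d^2)$ in the time $t$. During it $|\xi|=O_\alpha(d)$, and $\arg\xi$ changes by $\Theta(\beta)+O_\alpha(d)$.

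Consider a continuous determination of the angle from $e_{c'}$ to $-\ii\xi(t_*)$. The directions $e_c$ and $e_{c'}$ vary by less than $1/4$ over the family. So the values of this angle at the two endpoints differ by at least $4\pi-1$. On a suitable subinterval it runs exactly through $[-\alpha,\alpha]$ modulo $2\pi$. This gives a fan along $c'$.

\step{4}{Increments}
Formula \eqref{dt} follows from $dt=2\pi|\xi|^2ds/\gamma$ and the value of $s_2$. Integrating \eqref{imp} before and after $s_1$, we get $x(t)-x(0)=O_\alpha(d)$ and
\[
\Gamma_m\big(x_m(t_*)-x_m(0)\big)=\Gamma_mu_mt_*-\gamma\delta_{mj}\big(\xi(s_1)-\xi(0)\big)-\gamma\delta_{mk}\big(\xi(t_*)-\xi(s_1)\big)+O_\alpha(d^2).
\]
Both $\xi(0)$ and $\xi(s_1)$ are equal to $d\,e_c^\perp+O(\alpha d)$. By \eqref{size} and Step 3, $\xi(t_*)=d\,e_{c'}^\perp+O(\alpha d)$. This proves \eqref{dx}.
\end{proof}

\subsection{Removing the control}

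\begin{proof}[Proof of Proposition \ref{real}]
It is enough to approximate a curve $y$ as in Lemma \ref{switch}. We extend its last stage slightly beyond $T$.

At each switching time $t_m$ choose a finite sequence of chords, free for $y(t_m)$, which leads from the initial vortex of $c_m$ to that of $c_{m+1}$. It is obtained by subdividing any segment joining them. Let $\cK$ be a compact neighbourhood of the curve $y$. Choose $c_0$ and $L$ so that all the chords in use have clearance at least $2c_0$ and length at most $L/2$, at the points of $y$ where they are used.

Put $D(x)=\exp\big(2\pi\gamma^{-2}(E(x)-E(y(0)))\big)$. On the $m$-th stage we reparametrize $y$ by a variable $\tau$, so that
\begin{equation}\label{tau}
\frac d{d\tau}(t,y)=\frac{2\pi}{\gamma}D(y)\,l_{c_m}(y)\,\big(1,\ u(y)+V^{c_m}(y)\big).
\end{equation}
Let $\tau_m$ be the duration of that stage in the variable $\tau$. For small $d_0>0$ we prescribe the following finite itinerary. For $m=1,\dots,\nu$, the dipole makes $\lfloor\tau_m/(2d_0)\rfloor$ round trips along $c_m$, and then follows the connecting chords.

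We start from the fan along $c_1$ given by $x=y(0)$, $|\xi|=d_0$, $w=\ii R$ and $\phi\in[-\alpha,\alpha]$. We then apply Lemma \ref{flight} to the successive chords of the itinerary, as long as its hypotheses hold.

By \eqref{size}, each flight starts with $d=d_0D(x)(1+O(\alpha^2))$. Consider a round trip along $c=(j,k,p)$ which is followed by another one. Both of its flights end with a reversal of direction. So \eqref{dt} and \eqref{dx} give the increments
\[
\Delta t=\frac{4\pi d\,l_c}{\gamma}+O(\alpha d_0),\qquad
\Gamma_m\Delta x_m=\Gamma_mu_m\Delta t+2\gamma d\,(\delta_{mk}-\delta_{mj})e_c^\perp+O(\alpha d_0).
\]
Since $2\gamma d\,e_c^\perp=(4\pi d\,l_c/\gamma)\,\gamma^2K_0(h_c)$, this is one step of length $2d_0$ of the explicit Euler scheme for \eqref{tau}, with an error $O(\alpha d_0)$. The number of all the other flights is independent of $d_0$, and each of them changes $(t,x)$ by $O(d_0)$.

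By the discrete Gronwall lemma, after every flight and for every member of the current fan, $(t,x)$ is within $O(\alpha+d_0)$ of the corresponding point of the solution of \eqref{tau}. If we take first $\alpha$ and then $d_0$ small, this implies the hypotheses of Lemma \ref{flight} for the next flight. By induction the whole itinerary is realized.

Any parameter in the last subinterval gives a collision-free solution defined beyond $T$. Along it $x(t)-y(t)=O(\alpha)+O_\alpha(d_0)$ and $\xi=O_\alpha(d_0)$.
\end{proof}

\section{Stress estimates}

In this section $\omega$, $\Lambda$ and $M$ are as in Theorem \ref{main}, and $\eta>0$. We fix a smooth probability density $\vartheta$ supported in $B_1(0)$.

\begin{lemma}\label{reg}
There is $\tilde\omega\in C^\infty([0,T]\times\T^2)$, with constant mean, such that $\dist(\tilde\omega,\omega)\le\eta$, $M(\tilde\omega)\le M$ and $k_{\tilde\omega}\le k_\omega$. With $\tilde u=K*\tilde\omega$, its residual $\cE=\partial_t\tilde\omega+\dv(\tilde u\tilde\omega)$ satisfies
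\begin{equation}\label{res}
\Big|\int\cE_t\varphi\,dx\Big|\le\delta\,[\varphi]\quad\text{for all }t,\varphi,\qquad\text{where }\ \delta:=\Lambda+2Ma(\omega)+\eta .
\end{equation}
\end{lemma}
\begin{proof}
Let $\zeta$ be a smooth probability density compactly supported in $(0,T)$. Write $\langle\cdot\rangle$ for the average over $(s,h)$ with weight $\zeta(s)\vartheta(h)$. For small $\ell>0$ put $t_s=(1-\ell)t+\ell s$, and define
\[
\int\varphi\,\tilde\omega_t\,dx=\Big\langle\int\varphi(x+\ell h)\,d\omega_{t_s}(x)\Big\rangle .
\]
This function is smooth. Its mean is constant, by \eqref{defect} with $\varphi=1$. It is an average of translates of the measures $\omega_{t_s}$, which gives the bounds on $M(\tilde\omega)$ and $k_{\tilde\omega}$. Also $\dist(\tilde\omega,\omega)\to0$ as $\ell\to0$.

We have $\int\cE_t\varphi=\frac d{dt}\int\varphi\,\tilde\omega_t-B_\varphi(\tilde\omega_t)$. Apply \eqref{defect} to the first term, and then \eqref{near} to both $\omega_{t_s}$ and $\tilde\omega_t$. We find that $\int\cE_t\varphi$ differs by at most $(\Lambda+2Mk_\omega(r)+C\ell M^2)[\varphi]$ from
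\[
\Big\langle\int\nabla\varphi(x+\ell h)\cdot\Big((K^r*\omega_{t_s})(x)-(K^r*\tilde\omega_t)(x+\ell h)\Big)\,d\omega_{t_s}(x)\Big\rangle .
\]
For fixed $r$, the function $(t,x)\mapsto(K^r*\omega_t)(x)$ is uniformly continuous. Hence the difference in parentheses tends to zero uniformly as $\ell\to0$. We choose first $r$ and then $\ell$ small.
\end{proof}

Next we represent the residual by a stress with a sign.

\begin{proposition}\label{stress}
There are smooth fields $g$, $F$ and $S$ on $[0,T]\times\T^2$, with $S$ symmetric and positive semidefinite, such that for every $t$
\[
\cE=-\dv g,\qquad g^\perp=\dv S+F,\qquad\int F\,dx=0,\qquad\int(\tr S+|F|)\,dx\le8\delta .
\]
\end{proposition}
\begin{proof}
Fix $t_0$. By \eqref{res} and the Hahn--Banach theorem, there are a symmetric matrix measure $S_0$ and a vector measure $F_0$, each of total variation at most $\delta$, with
\[
\int\cE_{t_0}\varphi\,dx=-\int\nabla\nabla^\perp\varphi:dS_0+\int\nabla^\perp\varphi\cdot dF_0 .
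\]
Since $\dv\nabla^\perp\varphi=0$, we may replace $S_0$ by $S_0+|S_0|I$. This measure is positive semidefinite, and its trace has mass at most $4\delta$.

Now convolve with $\vartheta_\ell=\ell^{-2}\vartheta(\cdot/\ell)$. Since $\cE$ is smooth and has zero mean, the field
\[
f_t=-\nabla\Delta^{-1}(\cE_t-\cE_{t_0}*\vartheta_\ell)
\]
has $L^1$ norm at most $\delta$ when $\ell$ is small and $t$ is close to $t_0$. For these $t$, the fields $S=S_0*\vartheta_\ell$ and $F=F_0*\vartheta_\ell+f_t^\perp$ define a $g$ with $\cE_t=-\dv g$. We glue these local choices by a smooth partition of unity in $t$. Finally we subtract from $F$ its mean. This does not change $\dv g$ and at most doubles $\int|F|$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Approximation by controlled vortices}

We keep the notation of Section 5. We split $\tilde\omega=\rho^+-\rho^-$ into the smooth positive densities
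\[
\rho^\pm=\tfrac12\Big(\sqrt{\tilde\omega^2+\eta^2}\pm\tilde\omega+\lambda(t)\Big),\qquad
\lambda(t)=M+\eta-\int\sqrt{\tilde\omega_t^2+\eta^2}\,dx\ge0 .
\]
Their masses $m^\pm$ are constant in time, and
\begin{equation}\label{rho}
m^++m^-=M+\eta,\qquad\rho^++\rho^-\le|\tilde\omega|+M+2\eta .
\end{equation}
Define the fluxes $J^-=-\nabla\Delta^{-1}\partial_t\rho^-$ and $J^+=J^-+\tilde u\tilde\omega+g$. Then
\begin{equation}\label{flux}
\partial_t\rho^\pm+\dv J^\pm=0,\qquad\int(J^+-J^-)\,dx=0,
\end{equation}
where the last identity uses $\int F=0$ and the oddness of $K$. The flows $Y^\pm_t$ of the smooth fields $v^\pm=J^\pm/\rho^\pm$ carry $\rho_0^\pm$ to $\rho_t^\pm$.

\begin{proposition}\label{rec}
Let $\gamma^2=160\pi\delta$. For all large $n$ there is a controlled trajectory of $2n$ vortices, $n$ with circulation $m^+/n$ and $n$ with circulation $-m^-/n$, such that
\begin{equation}\label{emp}
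\sup_t\Big\|\sum_{\pm\Gamma_k>0}|\Gamma_k|\,\delta_{x_k(t)}-\rho^\pm_t\Big\|_*\longrightarrow0\qquad\text{as }n\to\infty .
\end{equation}
\end{proposition}
\begin{proof}
Clearly $|\Gamma_k|\le\gamma/2$ for large $n$. In this proof $|x_j-x_k|$ denotes the distance on the torus.

\step{1}{Choice of the trajectories}
Take the points $x_k^0$ from two infinite independent samples with laws $\rho_0^\pm/m^\pm$. We use the strong law of large numbers, for empirical measures and for $U$-statistics with integrable kernel. It lets us fix a realization with distinct points for which the empirical measures converge and
\begin{equation}\label{ustat}
\limsup_{n\to\infty}\sum_{\substack{j\ne k,\ \Gamma_j\Gamma_k>0\\|x_j^0-x_k^0|\le r}}\frac{\Gamma_j\Gamma_k}{|x_j^0-x_k^0|}\le Cr\qquad\text{for all }r>0 .
\end{equation}
Put $x_k(t)=Y_t^-(x_k^0)$ for the negative vortices and $x_k(t)=Y^+_t(x_k^0)+\sigma_n(t)$ for the positive ones. The common translation $\sigma_n$ is determined, up to $\sigma_n(0)$, by
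\begin{equation}\label{zero}
\sum_k\Gamma_k\dot x_k=0 .
\end{equation}
By \eqref{flux}, $\dot\sigma_n\to0$ uniformly. Vortices of the same sign never meet. The values of $\sigma_n(0)$ for which two vortices of opposite signs meet lie on finitely many $C^1$ curves in $\T^2$. We choose $\sigma_n(0)\to0$ outside these curves.

Then $x$ is a $C^1$ curve of configurations and \eqref{emp} holds. Moreover $\dot x_k=v^\pm(t,x_k)+o(1)$, uniformly in $t$ and $k$. It remains to prove \eqref{incl}.

\step{2}{Duality}
For $w\in(\R^2)^{2n}$ and $c=(j,k,p)$ put $Q_c(w)=(w_k-w_j)\cdot h_c/l_c^2$. By \eqref{Vc},
\[
\sum_m\Gamma_mV^c_m\cdot w_m^\perp=\frac{\gamma^2}{2\pi}Q_c(w)=80\,\delta\,Q_c(w).
\]
Call $w$ \emph{admissible} if $Q_c(w)\le1$ for all the chords of length at most $3$. For $j\ne k$ and a unit vector $\nu$, some chord from $j$ to $k$ has $|h_c-2\nu|<1$, and so $h_c\cdot\nu\ge1$ and $l_c\le3$. Thus every admissible $w$ satisfies $|w_k-w_j|\le9$.

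Consider
\[
W(t,w)=\sum_k\Gamma_k\big(\dot x_k-u_k(x)\big)\cdot w_k^\perp .
\]
By \eqref{zero} and the oddness of $K$, it vanishes on constant $w$. If \eqref{incl} fails at time $t$, the separation theorem gives a $w$ with $W(t,w)>80\,\delta\max_{l_c\le3}Q_c(w)$. This maximum is positive. Indeed, otherwise all the positive multiples of $w$ would be admissible, so $w$ would be constant and both sides would vanish. We may therefore normalize the maximum to $1$ and subtract $w_1$. It is enough to show that, for large $n$,
\begin{equation}\label{goal}
W(t,w)\le80\,\delta\qquad\text{for all $t$ and all admissible $w$ with }\max_k|w_k|\le9 .
\end{equation}

\step{3}{Passage to the limit}
Suppose that \eqref{goal} fails along a sequence $n\to\infty$, with times $t_n\to t$ and vectors $w^n$. Up to a subsequence, the measures
\[
\sum_{\pm\Gamma_k>0}|\Gamma_k|\,\delta_{(x_k(t_n),w^n_k)}
\]
converge to measures $\pi^\pm$ whose first marginals are $\rho_t^\pm$. Every point in the support of $\pi^++\pi^-$ is a limit of atoms, so this support satisfies the hypothesis of Lemma \ref{mono}. Since $\rho^\pm_t>0$, there is a single field $w$, with $|w|\le9$, such that $\pi^\pm=(\mathrm{id},w)_\#\rho^\pm_t$. Consequently
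\[
\sum_k\Gamma_k\dot x_k\cdot(w^n_k)^\perp\to\int(J^+-J^-)\cdot w^\perp,\qquad
\sum_{j\ne k}\Gamma_j\Gamma_kK^r(x_k-x_j)\cdot(w^n_k)^\perp\to\int\tilde\omega\,(K^r*\tilde\omega)\cdot w^\perp .
\]
The singular part of \eqref{split} contributes to $W$ the quantity
\[
-\frac1{2\pi}\sum_{j<k}\Gamma_j\Gamma_k\,\chi(h_c/r)\,Q_c(w^n),
\]
where $c$ is a shortest chord from $j$ to $k$. We bound it from above, in two different ways.

For pairs of opposite signs we use $Q_c\le1$. Their total contribution is at most $Cr^2+o(1)$, by \eqref{emp}. For pairs of the same sign we use $|Q_c|\le9/|x_j-x_k|$. Their distances are comparable to the initial ones, because the flows $Y^\pm_t$ are bi-Lipschitz. By \eqref{ustat} their total contribution is at most $Cr+o(1)$.

Letting $n\to\infty$ and then $r\to0$, we obtain from Lemma \ref{mono} and Proposition \ref{stress}
\[
\limsup_nW(t_n,w^n)\le\int g\cdot w^\perp=-\int(\dv S+F)\cdot w\le\int(\tr S+9|F|)\le72\,\delta .
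\]
This contradiction proves \eqref{goal}.
\end{proof}

\subsection{Splitting the vortices}

The second part of the next lemma is the localization theorem of Marchioro and Pulvirenti \cite{MP}. We include a proof for the torus, based on higher moments as in \cite{ISG}.

\begin{lemma}\label{des}
Let $\hat\omega=\sum_k\Gamma_k\delta_{y_k}$ be given by a collision-free solution of \eqref{PV} on $[0,T]$, and let $\eta>0$. For all large $N$ there is $\omega'\in\cV_N$ with
\[
\dist(\omega',\hat\omega)+\dist(|\omega'|,|\hat\omega|)\le\eta .
\]
There is also $\omega'\in\cS$ with this property.
\end{lemma}
\begin{proof}
In the first case we replace $|\Gamma_k|$ by $n_k/N$, with $n_k=\lceil N|\Gamma_k|\rceil$. By continuous dependence this changes the solution little when $N$ is large. We fix such an $N$, and replace the $k$-th vortex by $n_k$ distinct vortices of circulation $\operatorname{sign}(\Gamma_k)/N$ in $B_\eps(y_k(0))$. In the second case we solve \eqref{Eu} with initial datum $\sum_k\Gamma_k\vartheta_\eps(\cdot-y_k(0))$. In both cases it suffices to show that the $k$-th group stays within $o(1)$ of $y_k(t)$ as $\eps\to0$.

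Let $\mu_k$ be the probability distribution of the $k$-th group, lifted to the plane. Let $c_k$ be its barycentre, and $m_p=\int|x-c_k|^pd\mu_k$. We argue while every group stays within a small fixed distance of $y_k$. On the $k$-th group the velocity is then $\Gamma_kK_0*\mu_k+b_k$, with $b_k$ uniformly Lipschitz. The first term changes neither $c_k$ nor $m_2$. Hence $\dot m_2\le Cm_2$, so that $m_1\le m_2^{1/2}\le C\eps$. It follows that $\dot c_k=u_k(c)+O(\eps)$ and $c_k=y_k+O(\eps)$.

In the first case $m_2$ controls the diameter of the group. The sum of $\log|z_a-z_b|$ over the pairs in a group is conserved by the $K_0$ interaction, and so has a bounded derivative. Hence there are no collisions.

In the second case take $c_k$ as the origin. We have
\[
\big|K_0(x-y)\cdot(|x|^{10}x-|y|^{10}y)\big|=\frac{|x^\perp\cdot y|\,\big||x|^{10}-|y|^{10}\big|}{2\pi|x-y|^2}\le C\big(|x|\,|y|^9+|y|\,|x|^9\big).
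\]
Thus $\dot m_{12}\le C(m_{12}+\eps\,m_{12}^{3/4})$, and $m_{12}\le C\eps^4$.

Consider a particle of the group at distance $\varrho\le1$ from $c_k$. The part of $\mu_k$ in $B_{\varrho/2}$ gives it a radial velocity at most $Cm_1/\varrho^2$. The rest of $\mu_k$ has mass at most $C\eps^4\varrho^{-12}$ and density at most $C\eps^{-2}$. Its velocity field is therefore bounded by $C(\eps^4\varrho^{-12}\eps^{-2})^{1/2}=C\eps\varrho^{-6}$. So $\dot\varrho\le C\varrho+C\eps\varrho^{-6}$, which gives $\varrho\le C\eps^{1/7}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eta>0$, and let $\delta$ and $\gamma$ be as in Lemma \ref{reg} and Proposition \ref{rec}. Take the controlled trajectory of Proposition \ref{rec} with $n$ large, and apply Proposition \ref{real} with $\eps$ small. We obtain an exact solution of \eqref{PV} whose vorticity
\[
\hat\omega=\sum_k\Gamma_k\delta_{\hat x_k}+\gamma(\delta_{z_+}-\delta_{z_-})
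\]
satisfies $\dist(\hat\omega,\tilde\omega)\le\eta$ and $\dist(|\hat\omega|,\nu)\le\eta$, where $\nu=\rho^++\rho^-+\gamma(\delta_{z_+}+\delta_{z_-})$.

By Lemma \ref{des}, for all $N\ge N(\eta)$ there is $\omega'\in\cV_N$ with $\dist(\omega',\omega)\le3\eta$ and $\dist(|\omega'|,\nu)\le2\eta$. There is also such an $\omega'$ in $\cS$. We test the last inequality with $1$, and with a Lipschitz cutoff between $B_r(x)$ and $B_{2r}(x)$. By \eqref{rho},
\[
M(\omega')\le M+2\gamma+3\eta,\qquad
k_{\omega'}(r)\le k_\omega(2r)+4\pi r^2(M+2\eta)+2\gamma+2\eta\max(1,1/r).
\]
Finally we let $\eta=\eta_N$ tend to zero slowly. Then $2\gamma$ tends to $2\sqrt{160\pi(\Lambda+2Ma(\omega))}$, which is at most $m$ for a suitable $C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
Assume (a). Theorem \ref{main} applies with $m=0$, and gives (b) and (c). Lower semicontinuity of the total variation gives $M(\omega^N)\to M(\omega)$. If $\|\omega_t\|=M(\omega)$, every limit point of $|\omega^N_t|$ dominates $|\omega_t|$ and has the same mass. It is therefore equal to $|\omega_t|$.

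Conversely, assume (b) or (c). Lower semicontinuity on open balls gives $k_\omega\le\liminf_Nk_{\omega^N}$, so $a(\omega)=0$. For fixed $r$ and $t$, the integral $\int\nabla\varphi\cdot(K^r*\omega^N_t)\,d\omega^N_t$ converges to the same expression for $\omega_t$. By \eqref{near} and non-concentration, $B_\varphi(\omega^N_t)\to B_\varphi(\omega_t)$ boundedly in $t$. Hence $\omega$ is a weak solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
By \eqref{near}, a bounded sequence of weak solutions satisfies \eqref{lip} with a uniform constant, and so does its limit. Conversely, \eqref{lip} and \eqref{near} show that $\omega$ has finite defect, and Theorem \ref{main} applies.
\end{proof}

\end{document}
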